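# Min-max realization of all anisotropic widths in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** On a closed manifold of dimension $n+1\ge3$, every $p$-width of every smooth even elliptic integrand is realized by an embedded anisotropic minimal hypersurface with integer multiplicities and $\mathcal H^{n-2}$-null singular set. In dimension three the surface is smooth. Previous results with this regularity required one-parameter sweepouts, or low dimension together with a restriction on the integrand.

## 1. Introduction

Let $(M^{n+1},g)$ be a closed connected smooth Riemannian manifold, $n\ge2$. An *elliptic integrand* is a function $\Phi$ on $TM$, smooth and positive off the zero section, such that $\Phi(x,tv)=|t|\Phi(x,v)$ and $D_v^2\Phi(x,v)$ is positive definite on $v^\perp$.

For an $n$-varifold $V$, let $\mu_V$ be the projection to $M$ of $\Phi(x,\nu)\,dV$, and put $\mathbf\Phi(V)=\mu_V(M)$. Let $\mathcal C$ be the space of sets of finite perimeter. For $E\in\mathcal C$, the symbols $\mu_E$ and $\mathbf\Phi(E)$ refer to the reduced boundary $\partial^*E$.

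Let $\tilde X\to X$ be a double cover of a finite simplicial complex whose class $w\in H^1(X;\mathbb Z_2)$ satisfies $w^p\neq0$. A *$p$-sweepout* is an $L^1$-continuous map $\Gamma:\tilde X\to\mathcal C$ that is *odd*, meaning $\Gamma(-x)=M\setminus\Gamma(x)$. These maps are the lifts of the usual $p$-sweepouts by mod 2 cycles. The *$p$-width* is
$$\omega_p=\omega_p(\Phi)=\inf_\Gamma\sup_x\mathbf\Phi(\Gamma(x))\in(0,\infty).$$
By restricting to the $p$-skeleton, we always assume $\dim X\le p$. Requiring continuity in mass does not change $\omega_p$ (Lemma 3.2).

### Previous results

* De Philippis, De Rosa and Li [DDL], following [DD], proved that every $\Phi$ admits an embedded $\Phi$-minimal hypersurface with $\mathcal H^{n-2}$-null singular set. They replace the missing monotonicity formula by a density bound derived from nested sweepouts, which is a one-parameter construction. For $n=2$, Jiao and Zou [JZ] added index and generic multiplicity one theorems, also for one parameter.
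* For $n=2$, De Rosa, Halavati and Wang [DHW] realize multiparameter widths by surfaces that are smooth outside finitely many points. They remove these points if the ellipticity ratio of $\Phi$ is less than $8$, or under a condition implied by $C^3$-pinching.
* De Rosa and Halavati [DH] proved a Weyl law for $\omega_p(\Phi)$. They realize all $\omega_p(\Phi)$ by smooth hypersurfaces when $3\le n+1\le6$ and $\Phi$ is sufficiently close to the area integrand.

### New results

We remove the restrictions on the number of parameters, the dimension and the integrand. Call nonempty open sets $U_1,\dots,U_L$ *$\sigma$-separated* if
$$\operatorname{dist}(U_a,U_b)>\min(\operatorname{diam}U_a,\operatorname{diam}U_b)+\sigma\qquad(a\ne b).$$

**Theorem 1.** *For every $n\ge2$, every elliptic integrand $\Phi$ and every $p\ge1$, there are a smooth embedded $\Phi$-minimal hypersurface $\Sigma$ and a locally constant positive integer function $m$ on $\Sigma$ such that $V=m|\Sigma|$ is $\Phi$-stationary in $M$ and*
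$$\mathbf\Phi(V)=\omega_p(\Phi),\qquad \mathcal H^{n-2}(\overline\Sigma\setminus\Sigma)=0 .$$
*In particular, if $n=2$ then $\Sigma$ is a smooth closed surface. Moreover, there is $L=L(M,g,p)$ such that $\Sigma$ is stable in at least one of any $L$ open sets that are $0$-separated.*

The case $p=1$ already implies the main existence theorem of [DDL]. For $n\geq3$, even minimizers can be singular in dimension $n-3$ [Mo]. We do not prove multiplicity one or a Morse index bound. For $n\ge3$ we do not claim that $\Sigma$ has finitely many components.

**Corollary 2.** *Let $\Phi$ be any elliptic integrand.*

*(a) If $n=2$, then for a residual set of $f\in C^\infty(M)$ the union of the closed embedded $e^f\Phi$-minimal surfaces is dense in $M$.*

*(b) For every $n\ge2$ and a dense set of $f\in C^\infty(M)$, there are infinitely many connected embedded $e^f\Phi$-minimal hypersurfaces with finite area and $\mathcal H^{n-2}$-null singular set.*

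The proof has four parts.

1. We prove a compactness theorem for stable hypersurfaces that needs no uniform density bound (§2). Such a bound is assumed in [Al] and [DDL].
2. A penalization shows that an almost minimizing limit is *itself* a limit of almost stable hypersurfaces (§4). No gluing of replacements is needed.
3. We run min-max for an energy that is capped on small cells (§5). This gives stationarity, and a mass bound at one small scale.
4. For $n=2$, we propagate that bound to all larger scales, using that an embedded surface with many sheets is almost stable (§7).

### Quoted results

We use standard geometric measure theory [AFP, Si], including the Michael–Simon inequality for area, and standard elliptic theory. We also use the following results.

**(R1)** Suppose $\mathbf\Phi(\Omega)\le\mathbf\Phi(E)+Cr^{n+1}$ whenever $E\Delta\Omega\Subset B_r(x)\Subset U$ and $r$ is small. Then $\Sigma=\partial^*\Omega\cap U$ is an embedded $C^{1,\gamma}$ hypersurface for some $\gamma>0$, and $\mathcal H^{n-2}(U\cap\overline\Sigma\setminus\Sigma)=0$. This is the regularity theory for almost minimizers [Bo, DS], combined by the usual blow-up argument with the singular set estimate of [SSA].

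**(R2)** Consider a properly embedded $\Phi$-minimal surface in a punctured three-dimensional ball. If it has finite total curvature and quadratic area growth at the puncture, then it extends to a smooth embedded surface. This is [W1, Theorem 2], as used in [DDL, §5].

**(R3)** The Weyl law [DH, Theorem 1.2], needed only for Corollary 2, states that
$$p^{-\frac1{n+1}}\omega_p(\Phi)\to\Big(\int_M a(\Phi(x,\cdot))^{\frac{n+1}n}\Big)^{\frac n{n+1}},$$
where $a$ is positive and homogeneous of degree one.

## 2. Compactness without uniform density bounds

Let $\Sigma$ be a smooth embedded $\Phi$-minimal hypersurface, and let $\tilde\Sigma$ be its double cover by unit normals. Write $\mathcal Q(u)$ for the second variation with normal speed $u\in C_c^\infty(\tilde\Sigma)$. We call $\Sigma$ *$\beta$-stable* if $\mathcal Q(u)\ge-\beta\int u^2$ for all such $u$, and *stable* if this holds with $\beta=0$.

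We call $\Sigma\subset U$ *admissible in $U$* if:

* it has finite area;
* $\operatorname{Sing}\Sigma=U\cap\overline\Sigma\setminus\Sigma$ is $\mathcal H^{n-2}$-null;
* the ratios $r^{-n}\mathcal H^n(\Sigma\cap B_r(x))$ are bounded for $x$ in compact subsets of $U$.

The last bound enters no estimate. It only provides cutoff functions that vanish near $\operatorname{Sing}\Sigma$, tend to $1$, and have Dirichlet energy tending to $0$. Thus $|\Sigma|$ is $\Phi$-stationary in $U$, and the integral inequalities below hold across $\operatorname{Sing}\Sigma$.

**Theorem 2.1.** *Let $\Phi_j\to\Phi$ smoothly. Let $\Sigma_j$ be admissible in $U$ and $\beta_j$-stable for $\Phi_j$, with areas and $\beta_j$ bounded. Then a subsequence converges as varifolds to $m|\Sigma|$, where $\Sigma$ is a smooth embedded $\Phi$-minimal hypersurface, $\mathcal H^{n-2}(\operatorname{Sing}\Sigma)=0$, and $m$ is a locally constant positive integer.*

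*The supports converge locally in Hausdorff distance, and the convergence is smooth with $m$ sheets near each point of $\Sigma$. If $\beta_j\to0$, then $\Sigma$ is stable.*

### Local formulas

Fix a finite atlas. In a chart, the energy is that of an elliptic integrand on a Euclidean domain. There we use the Euclidean normal $\nu$, area, and second fundamental form $A=d\nu$. This changes $\beta$ by a bounded factor. The integrands that occur, and their blow-ups $\Phi(x_0+rx,v)$ for $r\le1$, are uniformly elliptic and bounded in $C^\infty$. Constants in this section depend only on these bounds, on $n$, and on a bound for $\beta$.

Put $\Psi=D_v^2\Phi(x,\nu)|_{T\Sigma}$ and $\epsilon=\|D_x\Phi\|_{C^2}$. The Euler–Lagrange equation is
$$H_\Phi:=\operatorname{tr}(\Psi A)+\sum_i\partial_{x_i}\partial_{v_i}\Phi(x,\nu)=0 .$$
The linearization of $-H_\Phi$ has the form $\mathcal Lu=\operatorname{div}(\Psi\nabla u)+qu$, and $\mathcal Q(u)=-\int u\mathcal Lu$.

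Differentiating $H_\Phi$ along translations of $\Sigma$ bounds $\mathcal L\nu$. Also, $|\nu|=1$ gives $\nu\cdot\mathcal L\nu=q-\operatorname{tr}(\Psi A^2)$. Hence
$$|\operatorname{tr}(\Psi A)|\le C\epsilon,\qquad|\mathcal L\nu|+|q-\operatorname{tr}(\Psi A^2)|\le C\epsilon(1+|A|).\tag{2.1}$$
Consequently, any compactly supported $\varphi$ with $\mathcal Q(\varphi)\ge-\beta\int\varphi^2$ satisfies
$$\int|A|^2\varphi^2\le C_0\int|\nabla\varphi|^2+C(\beta+\epsilon)\int\varphi^2,\tag{2.2}$$
where $C_0$ depends only on the ellipticity constants.

For a unit vector $e$, define the *tilt* $\theta_e=|\nu-(\nu\cdot e)e|$. The next lemma adapts Bellettini's De Giorgi iteration [Be]. The underlying tilt inequality goes back to Schoen; see [SS, Al].

**Lemma 2.2.** *There are $k,\varepsilon_0>0$ with the following property. Let $\Sigma$ be admissible and $\beta$-stable in $B_1$, and suppose $\mathcal H^n(\Sigma\cap\{\theta_e>k\})\le\varepsilon_0$. Then, in $B_{1/8}$, the set $\overline\Sigma$ agrees with a finite disjoint union of smooth $\Phi$-minimal graphs over the disk $D_{1/4}\subset e^\perp$. These graphs lie in $\overline\Sigma$ and have slope at most $1/10$.*

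*Proof.* Write $\theta=\theta_e=G(\nu)$, where $G(v)=|v-(v\cdot e)e|$. Where $\theta>0$, let $P$ be the projection onto $\{e,\nu\}^\perp$, which is a hyperplane of $T\Sigma$. Since $G$ is one-homogeneous and $D^2G(\nu)=P/\theta$,
$$\mathcal L\theta=DG(\nu)\cdot\mathcal L\nu+\theta^{-1}\operatorname{tr}(\Psi APA).$$
The last term is at least $c|PA|^2$. In an adapted frame, $PA$ controls all entries of $A$ except one diagonal entry. The bound on $\operatorname{tr}(\Psi A)$ controls that entry. Thus $|A|^2\le C(|PA|^2+1)$. By (2.1), we can fix $k\le1/40$ so small that
$$\mathcal L(\theta-l)=\mathcal L\theta-lq\ge c|A|^2-C\quad\text{on }\{\theta>0\},\qquad k\le l\le2k .$$
For $w=(\theta-l)_+$, integration by parts gives
$$\mathcal Q(w\varphi)=\int w^2\Psi(\nabla\varphi,\nabla\varphi)-\int\varphi^2w\,\mathcal L(\theta-l).$$
Therefore
$$\int(\theta-l)_+|A|^2\varphi^2\le C\int_{\{\theta>l\}}(|\nabla\varphi|^2+\varphi^2).\tag{2.3}$$

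Set $l_i=(2-2^{-i})k$, $r_i=\frac12+2^{-i-1}$ and $a_i=\mathcal H^n(\Sigma\cap B_{r_i}\cap\{\theta>l_i\})$. Let $l'$ and $r'$ be the midpoints of $[l_i,l_{i+1}]$ and $[r_{i+1},r_i]$. By (2.3),
$$\int_{B_{r'}\cap\{\theta>l'\}}|A|^2\le C8^ia_i .$$
Let $f$ be the product of a cutoff in $|x|$ between $r_{i+1}$ and $r'$ and a cutoff in $\theta$ between $l'$ and $l_{i+1}$. Since $|\nabla\theta|\le|A|$, the Michael–Simon inequality gives
$$a_{i+1}^{(n-1)/n}\le C\int(|\nabla f|+|A|f)\le C16^ia_i .$$
So $a_i\to0$ if $\varepsilon_0$ is small, and $\theta\le2k$ on $\Sigma\cap B_{1/2}$.

Let $\pi$ be the projection onto $e^\perp$. The set $S=\pi(\operatorname{Sing}\Sigma\cap\overline B_{1/2})$ is compact and $\mathcal H^{n-2}$-null. Take $z\in\Sigma\cap B_{1/8}$ with $\pi(z)\notin S$. The union of the rays from $\pi(z)$ that meet $S$ is closed and $\mathcal H^{n-1}$-null. Every other ray, restricted to $D_{1/4}$, lifts to $\Sigma$ starting from $z$, because the slope bound keeps the lift inside $B_{1/2}$.

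These lifts define a smooth solution $u$ with $|Du|\le1/10$ outside a closed $\mathcal H^{n-1}$-null set. It extends to a Lipschitz weak solution on $D_{1/4}$. This solution is smooth, with uniform interior estimates, and its graph lies in $\overline\Sigma$.

Over the connected set $D_{1/4}\setminus S$, two such graphs lie in the embedded hypersurface $\Sigma$. So they coincide or are strictly ordered there. By the strong maximum principle they are equal or disjoint over $D_{1/4}$. There are finitely many of them, since the area is finite. The allowed points $z$ are dense, so the graphs cover $\overline\Sigma\cap B_{1/8}$. ∎

The next lemma allows the areas to tend to infinity. Its last step is the slicing argument of Schoen and Simon [SS].

**Lemma 2.3.** *Let $\Sigma_j$ be admissible in $B_4$. Suppose that $|A_j|^2\mathcal H^n\llcorner\Sigma_j$ converges to a Radon measure $\lambda$ with $\mathcal H^{n-1}(\operatorname{spt}\lambda)=0$. Then there are $r>0$ and $e$ such that, along a subsequence,*
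$$\mathcal H^n(\Sigma_j\cap B_r\cap\{\theta_e>k\})\to0 .$$

*Proof.* Let $T_j(z)$ be the *affine* tangent hyperplane at $z\in\Sigma_j$. It is determined by $\pm(\nu,z\cdot\nu)$, so $|\nabla T_j|\le C|A_j|$. Pass to a subsequence such that
$$\lim_j\mathcal H^n\{z\in\Sigma_j\cap B_1:T_j(z)\in\mathcal U\}\in[0,\infty]$$
exists for each $\mathcal U$ in a countable base of the space of affine hyperplanes. Call a hyperplane *charged* if this limit is positive for all its basic neighborhoods.

It suffices to show that at most one charged hyperplane contains $0$. Indeed, let $e$ be its normal, or any unit vector if there is none. The hyperplanes through $0$ with $\theta_e\ge k$ form a compact set, covered by finitely many $\mathcal U$ with limit zero. For small $r$, these $\mathcal U$ also cover all hyperplanes with $\theta_e\ge k$ that meet $B_r$.

*Step 1: a charged hyperplane is almost entirely covered.* Let $P\ni0$ be charged, let $\pi$ be the projection onto $P$, and let $\eta>0$ be small. Choose a smooth function $\psi\ge0$ on hyperplanes, equal to $1$ near $P$, and supported on graphs over $P$ with slope and intercept less than $\eta$. On the disk $D_2\subset P$ define
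$$F_j(y)=\Big(\sum_{z\in\Sigma_j,\ \pi(z)=y}\psi(T_j(z))^2\Big)^{1/2}.$$
Since $z\in T_j(z)$, every contributing point is within $3\eta$ of $P$. Off the closed $\mathcal H^{n-1}$-null set $\pi(\operatorname{Sing}\Sigma_j\cap\overline B_3)$, the sum is locally a finite sum over graphs of small slope. Hence $F_j\in W^{1,2}(D_2)$, and for Borel sets $Z\subset D_2$,
$$\int_Z|DF_j|^2\le C_\psi\int_{\Sigma_j\cap B_3\cap\pi^{-1}(Z)}|A_j|^2 .$$

So $DF_j$ is bounded in $L^2$, and it tends to $0$ locally off the compact null set $\pi(\operatorname{spt}\lambda\cap\overline B_3)$. Thus $DF_j\rightharpoonup0$. By Rellich's theorem, $F_j-c_j\to0$ in $L^2$, where $c_j$ is the mean of $F_j$. Since $P$ is charged, $\liminf c_j>0$. Therefore $|\{F_j=0\}|\to0$.

*Step 2: slicing.* Suppose that $P'\ne P$ is also charged and contains $0$. Define $\psi'$ in the same way, with $\eta$ small compared with the angle between $P$ and $P'$. For $y\in P\cap P'\cap B_1$, consider the two-plane $\Pi_y=y+(P\cap P')^\perp$.

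Almost every $\Pi_y$ misses $\operatorname{Sing}\Sigma_j$. The projection of $\operatorname{spt}\lambda\cap\overline B_3$ to $P\cap P'$ is compact and null. So, by the coarea inequality, $\int_{\Sigma_j\cap\Pi_y\cap B_3}|A_j|^2d\mathcal H^1\to0$ in measure as a function of $y$. By Step 1 and Fubini's theorem, we can choose $y_j$ such that:

* $\Pi_{y_j}$ misses $\operatorname{Sing}\Sigma_j$;
* the curvature integral over the slice tends to $0$;
* the slice contains a point contributing to $F_j$ and a point contributing to $F_j'$.

Follow the slice curve in both directions from each of these two points. Along an arc of length at most $10$ in $B_3$, the normal of $\Sigma_j$ changes by $o(1)$. We obtain two arcs crossing the disk $\Pi_{y_j}\cap B_3$. They stay within $O(\eta)+o(1)$ of the lines $P\cap\Pi_{y_j}$ and $P'\cap\Pi_{y_j}$, so they intersect. At an intersection point the tangent plane of $\Sigma_j$ is close to both $P$ and $P'$, a contradiction. ∎

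*Proof of Theorem 2.1.* Work locally in a chart. By (2.2), we may assume that $|\Sigma_j|\to V$ and $|A_j|^2\mathcal H^n\llcorner\Sigma_j\to\lambda$. Let $S$ be the set of points of $\operatorname{spt}\|V\|$ near which $V$ is not an integer multiple of a smooth $\Phi$-minimal hypersurface.

If $x\in S$ and $r$ is small, then
$$\mathcal H^n(\Sigma_j\cap B_r(x)\cap\{\theta_e>k\})>\varepsilon_0r^n\quad\text{for all large }j\text{ and all }e.\tag{2.4}$$
Otherwise Lemma 2.2 gives, along a subsequence, a bounded number of ordered graphs that converge smoothly. Their limits are equal or disjoint by the maximum principle, so $x\notin S$.

Call $x$ *thin* if, for some $r_i\to0$, the measures $r_i^{2-n}\lambda(x+r_i\,\cdot)$ converge in $B_4$ to a Radon measure $\lambda'$ with $\mathcal H^{n-1}(\operatorname{spt}\lambda')=0$.

No point $x\in S$ is thin. If it were, choose $j_i$ so large that (2.4) holds for the radii $r_i,r_i/2,\dots,r_i/i$, and that the curvature measures of $(\Sigma_{j_i}-x)/r_i$ converge to $\lambda'$. This contradicts Lemma 2.3.

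We next show that $\mathcal H^{n-2}$-almost every point is thin. If $\liminf_{r\to0}r^{2-n}\lambda(B_r(x))=0$, we can take $\lambda'=0$. Otherwise $x$ belongs to one of the closed sets
$$K_l=\{y:\lambda(\overline B_r(y))\ge r^{n-2}/l\ \text{ for all }r\le1/l\}.$$
By the density theorems [AFP, §2.9], $\mathcal H^{n-2}$-almost every $x\in K_l$ satisfies
$$\lambda(B_r(x))=O(r^{n-2}),\qquad\lambda(B_r(x)\setminus K_l)=o(r^{n-2}).$$
At such a point a limit $\lambda'$ exists, and every $y\in\operatorname{spt}\lambda'$ is a limit of rescaled points of $K_l$. Hence $\lambda'(\overline B_t(y))\ge t^{n-2}/l$ for small $t$. It follows that $\operatorname{spt}\lambda'$ has locally finite $\mathcal H^{n-2}$ measure, so $x$ is thin. This proves $\mathcal H^{n-2}(S)=0$.

By (2.2), $V$ has locally bounded first variation for the *area* functional. Its $n$-density is therefore finite $\|V\|$-almost everywhere [Si, §40], and so $\|V\|(S)=0$. Thus $V=m|\Sigma|$ with $\Sigma=\operatorname{spt}\|V\|\setminus S$.

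If $x\notin S$, varifold convergence shows that Lemma 2.2 applies in a small ball about $x$ for all large $j$. This gives the smooth convergence and the Hausdorff convergence. Finally, if $\beta_j\to0$, lift a test function on a component of $\tilde\Sigma$ to the $m$ nearby sheets and pass to the limit. This proves stability. ∎

**Definition.** A varifold $V$ is *good in* an open set $U$ if, on every open $U'\Subset U$, it is the limit of a sequence as in Theorem 2.1 with $\beta_j\to0$.

Such a $V$ is $\Phi$-stationary in $U$. It equals $m|\Sigma|$ there, with $\Sigma$ stable and $\mathcal H^{n-2}(\operatorname{Sing}\Sigma)=0$. In particular, it is determined in $U$ by $\mu_V$. By a diagonal argument, a limit of varifolds that are good in $U$ is good in $U$.

## 3. Interpolation

Give $\mathcal C$ the strong metric $d(E,F)=|E\Delta F|+\operatorname{Per}(E\Delta F)$. Up to $\mathcal H^n$-null sets, $\partial^*(E\Delta F)=\partial^*E\,\Delta\,\partial^*F$. Hence the total variation of $\mu_E-\mu_F$ equals $\mathbf\Phi(E\Delta F)$.

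Boolean operations are $d$-continuous. To see this, write $D^{(1)}$ for the set of density points of $D$, and recall that
$$\operatorname{Per}(E\cap D)\le\operatorname{Per}(D)+\mathcal H^n(\partial^*E\cap D^{(1)}).$$
For fixed $E$, the last term tends to $0$ as $d(D,\emptyset)\to0$, by the trace theorem on the $C^1$ pieces of $\partial^*E$. Joint continuity follows because $\cap$ distributes over $\Delta$.

Match the $2^{n+1}$-adic subintervals of $[0,1]$ with the dyadic subcubes of $[0,1]^{n+1}$, preserving inclusion. Let $G_t$ be the union of the cubes whose intervals lie in $[0,t]$. For $t'<t$, the set $G_t\setminus G_{t'}$ consists of at most $2^{n+2}$ cubes of each generation, all of volume at most $t-t'$. Its perimeter is therefore at most $C(t-t')^{n/(n+1)}$.

Consequently, any small ball or uniformly bi-Lipschitz cube $Q\subset M$ of size $r$ has a *filling*. By this we mean a $d$-continuous increasing path $Q_t$ from $\emptyset$ to $Q$ with $\operatorname{Per}(Q_t)\le Cr^n$.

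The use of an obstacle problem in the next lemma is in the spirit of [CL].

**Lemma 3.1.** *For each $\eta>0$ there is $v(\eta)>0$ with the following property. Let $E^-\subset E^+$ in $\mathcal C$ satisfy $|E^+\setminus E^-|\le v(\eta)$. Then $I=\{E\in\mathcal C:E^-\subset E\subset E^+\}$ has a $d$-continuous contraction $H:I\times[0,1]\to I$ with $\mathbf\Phi(H(E,t))\le\mathbf\Phi(E)+\eta$.*

*Proof.* Let $F$ minimize $\mathbf\Phi$ on $I$, and put $D=(E^+\setminus E^-)^{(1)}$. Cover $M$ by $J=J(r)$ balls of radius $r$. Enlarge each to a radius in $(r,2r)$ for which its boundary meets $D$ in area at most $v/r$. Filling these balls one after another gives a $d$-continuous path $G_t$ from $\emptyset$ to $M$ with
$$\mathcal H^n(\partial^*G_t\cap D)\le Jv/r+Cr^n.$$
Put $H=(F\cap G_t)\cup(E\setminus G_t)$ and $H'=(E\cap G_t)\cup(F\setminus G_t)$. Both sets belong to $I$, and
$$\mathbf\Phi(H)+\mathbf\Phi(H')\le\mathbf\Phi(E)+\mathbf\Phi(F)+2\mu_{G_t}(D).$$
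Indeed, at almost every point of $\partial^*G_t\setminus D$, the traces of $E$ and $F$ agree on at least one side, so the total jump is unchanged.

Since $\mathbf\Phi(H')\ge\mathbf\Phi(F)$, the lemma follows by choosing first $r$ and then $v$ small. ∎

**Lemma 3.2.** *The infimum defining $\omega_p$ may be taken over $d$-continuous $p$-sweepouts.*

*Proof.* Let $\Gamma$ be a $p$-sweepout. For a simplex $\sigma$ of $\tilde X$, let $I_\sigma$ be the interval between the intersection and the union of the values of $\Gamma$ at its vertices. Subdivide $X$ so that Lemma 3.1 applies to every $I_\sigma$.

Keep the vertex values and extend by induction on skeleta. The map on $\partial\sigma$ takes values in $I_\sigma$, and the contraction extends it over $\sigma$. Do this on one simplex of each pair $\pm\sigma$, and take complements on the other. The supremum of the energy increases by at most $p\eta$. ∎

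## 4. Almost minimizing limits are good

Let $\mathbf F$ be a functional on $\mathcal C$. Following Pitts [Pi], call $\Omega$ *$(\varepsilon,\delta)$-minimizing for $\mathbf F$ in $U$* if there is no $d$-continuous path $\Omega_t$ starting at $\Omega$, with all $\Omega_t\Delta\Omega$ in one compact subset of $U$, such that
$$\mathbf F(\Omega_t)\le\mathbf F(\Omega)+\delta\ \text{ for all }t,\qquad\mathbf F(\Omega_1)\le\mathbf F(\Omega)-\varepsilon .$$

We penalize Pitts' replacement problem so that the replacement has the same limit as the original sequence. Related penalizations appear in [W2, CiL].

**Proposition 4.1.** *Let $\Omega_i$ be $(\varepsilon_i,\delta_i)$-minimizing for $\mathbf\Phi$ in $U$, where $\varepsilon_i\to0$ and $\delta_i>0$. Suppose that $\mu_{\Omega_i}(U)$ is bounded and $\mu_{\Omega_i}\to\mu$ in $U$. Then $\mu=\mu_V$ in $U$ for a varifold $V$ that is good in $U$.*

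*Proof.* Fix $U'\Subset U$. Choose $f_l\in C_c^\infty(U)$ with dense span in $C_0(U)$, such that $\sum_l\|f_l\|_{C^0}\le1$ and $\sum_l\|f_l\|_{C^a}<\infty$ for every $a$. Drop the index $i$, and assume $b:=\sqrt\varepsilon<1/2$. Define
$$J(E)=\Big(\int f_l\,d(\mu_E-\mu_\Omega)\Big)_l\in\ell^2,\qquad h(y)=\sqrt{1+|y|^2}-1,$$
$$\mathbf G(E)=\mathbf\Phi(E)+b\,h(J(E)).$$
The function $h$ is convex and $1$-Lipschitz. So $\mathbf G$ is a supremum of functionals of the form
$$E\mapsto\int\Big(1+b\sum_l a_lf_l\Big)d\mu_E+\text{const},\qquad|a|\le1 .$$
The weights are at least $1/2$. Hence $\mathbf G$ is lower semicontinuous in $L^1$.

*Step 1: a minimizer.* Let $\mathcal A$ be the set of endpoints of $d$-continuous paths from $\Omega$ that change $\Omega$ only in $\overline{U'}$ and satisfy $\mathbf\Phi\le\mathbf\Phi(\Omega)+\delta$ throughout.

Suppose that $E\in\mathcal A$, that $E'\Delta\Omega\subset\overline{U'}$, that $|E\Delta E'|\le v(\delta)$, and that both sets have energy at most $\mathbf\Phi(\Omega)$. Lemma 3.1, applied between $E\cap E'$ and $E\cup E'$, shows that $E'\in\mathcal A$.

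We have $\mathbf\Phi\le\mathbf G$ and $\mathbf G(\Omega)=\mathbf\Phi(\Omega)$. So an $L^1$ limit $\Omega^*$ of a minimizing sequence for $\mathbf G$ in $\mathcal A$ belongs to $\mathcal A$ and is a minimizer. For the same reason,
$$\mathbf G(\Omega^*)\le\mathbf G(E)\quad\text{whenever }E\Delta\Omega^*\subset U'\text{ and }|E\Delta\Omega^*|\le v(\delta).\tag{4.1}$$
The almost minimizing property gives $\mathbf\Phi(\Omega^*)>\mathbf\Phi(\Omega)-\varepsilon$. Since $\mathbf G(\Omega^*)\le\mathbf\Phi(\Omega)$, we get
$$h(J(\Omega^*))\le\sqrt\varepsilon,\qquad\mu_{\Omega^*}(U)\le\mu_\Omega(U).\tag{4.2}$$

*Step 2: regularity.* Put $a=Dh(J(\Omega^*))$, $w=b\sum_la_lf_l$ and $\Phi^*=(1+w)\Phi$. Since $D^2h\le\mathrm{Id}$, every $E$ as in (4.1) satisfies
$$\mathbf\Phi^*(\Omega^*)\le\mathbf\Phi^*(E)+\tfrac b2|J(E)-J(\Omega^*)|^2.\tag{4.3}$$
Use $E=\Omega^*\setminus B_r$ in (4.1), for a small ball $B_r\Subset U'$. The Lipschitz bound on $h$ gives
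$$(1-b)\mu_{\Omega^*}(\overline B_r)\le(1+b)\mu_E(\overline B_r)\le Cr^n.$$
Hence any competitor in $B_r$ that lowers $\mathbf\Phi^*$ changes $J$ by at most $Cr^n$. By (4.3), it lowers $\mathbf\Phi^*$ by at most $Cr^{2n}$. So (R1) applies to $\Sigma=\partial^*\Omega^*\cap U'$.

Along the flow of a vector field, $J$ changes by $O(t)$. Thus (4.3) shows that $\Sigma$ is $\Phi^*$-minimal. It is therefore smooth and admissible in $U'$.

*Step 3: almost stability.* Put $\phi_l=f_l/(1+w)$, and consider a variation with normal speed $u$. The derivative $\dot J_l$ is the first variation for the integrand $\phi_l\Phi^*$. Because $\Sigma$ is $\Phi^*$-minimal,
$$\dot J_l=\int_\Sigma u\,D\phi_l\cdot D_v\Phi^*(x,\nu).$$
So $|\dot J|^2\le C\mathcal H^n(\Sigma)\int u^2$. Expanding (4.3) to second order shows that $\Sigma$ is $Cb$-stable, with $C$ independent of $i$.

Now let $i\to\infty$. Then $\Phi^*_i\to\Phi$ smoothly, and $\mu_{\Omega_i^*}\to\mu$ in $U$ by (4.2). Theorem 2.1 gives a limit varifold in $U'$ with energy measure $\mu$. This varifold is determined by $\mu$, so the limits for different $U'$ agree. ∎

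## 5. Min-max for a capped energy

Fix a bi-Lipschitz cubulation of $M$ and subdivide it dyadically. For a sequence $s\to0$, we obtain Borel partitions of $M$ into *cells* $Q$ of diameter at most $s$. Up to its boundary, each cell is uniformly bi-Lipschitz to a cube of side $s$.

Fix $\alpha\in(0,1/2]$. Put $\kappa=s^{n-\alpha}$ and
$$\mathbf\Phi_s(E)=\sum_Q\min\{\mu_E(Q),\kappa\}.$$
Then $|\mathbf\Phi_s(E)-\mathbf\Phi_s(F)|\le\mathbf\Phi(E\Delta F)$. Call $Q$ *heavy* for $E$ if $\mu_E(Q)\ge\kappa$. Let $W_s$ be the infimum of $\max\mathbf\Phi_s\circ\Gamma$ over $d$-continuous $p$-sweepouts. Throughout this section $s$ is small.

**Lemma 5.1.** $W_s\le\omega_p\le(1+Cs^\alpha)W_s$.

*Proof.* The first inequality follows from Lemma 3.2.

For the second, let $\Gamma$ be a $d$-continuous $p$-sweepout. Since $\dim X\le p$, there is an odd continuous map $(a_0,\dots,a_p):\tilde X\to S^p$. Let $y_1$ be the first cube coordinate on a cell $Q$, and consider the usual polynomial family
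$$Z_Q(x)=\Big\{y\in Q:\sum_{l=0}^p a_l(x)y_1^l>0\Big\}.$$
It is $L^1$-continuous, has perimeter at most $Cs^n$, and satisfies $Z_Q(-x)=Q\setminus Z_Q(x)$.

Put $t_Q(x)=\min\{1,(2\mu_{\Gamma(x)}(Q)/\kappa-1)_+\}$. For every $Q$, replace $\Gamma(x)$ by $Z_Q(x)$ inside $Q_{t_Q(x)}$. The result is a $p$-sweepout $\Gamma'$.

Heavy cells are replaced completely. At most $2\mathbf\Phi_s(\Gamma(x))/\kappa$ cells are changed, each at a cost of at most $Cs^n$. Thus $\mathbf\Phi(\Gamma'(x))\le(1+Cs^\alpha)\mathbf\Phi_s(\Gamma(x))$. ∎

The next lemma is the Almgren–Pitts combinatorial argument [Pi], applied to $\mathbf\Phi_s$. Put $L_0=3^{2p+1}$.

**Lemma 5.2.** *Let $\varepsilon>0$ and $\delta=\varepsilon/(4L_0)$. There is $\Omega\in\mathcal C$ with $|\mathbf\Phi_s(\Omega)-W_s|\le\varepsilon$ that is $(\varepsilon,\delta)$-minimizing for $\mathbf\Phi_s$ in some member of every $2s$-separated family of $L_0$ open sets.*

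*Proof.* Choose a $d$-continuous $\Gamma$ with $\max\mathbf\Phi_s\circ\Gamma\le W_s+\varepsilon/4$. Let $X_0\subset X$ be the set where $\mathbf\Phi_s\circ\Gamma\ge W_s-\varepsilon$. Suppose that the conclusion fails for every slice over $X_0$.

Embed $X$ in $\mathbb R^{2p+1}$ and take a fine grid of closed cubes $R$, with open doubles $2R$. For each $R$ meeting $X_0$, pick $x_R\in R\cap X_0$. If the grid is fine enough, then
$$\mathbf\Phi(\Gamma(x)\Delta\Gamma(x_R))\le\delta/2\qquad\text{for }x\in X\cap2R .$$
The left side does not depend on the lifts to $\tilde X$. Each such cube has a $2s$-separated list of $L_0$ sets in which $\Gamma(x_R)$ is not $(\varepsilon,\delta)$-minimizing.

We select one set $U_R$ from each list. Among all sets remaining on the lists of untreated cubes, take one of least diameter and assign it to its cube. From the lists of the untreated neighboring cubes, discard the sets within distance $s$ of it. By separation, each list loses at most one set. Repeat this step. A cube has at most $L_0-1$ neighbors, so no list is exhausted. Neighboring cubes receive sets at distance greater than $s$.

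Let $\Gamma(x_R)\Delta D^R_t$ be a path in $U_R$ that violates the minimizing property. Choose a continuous function $t_R$ with values in $[0,1]$, equal to $1$ on $R$ and supported in $2R$. Let $\Gamma'(x)$ be the symmetric difference of $\Gamma(x)$ with all the sets $D^R_{t_R(x)}$. This is a $d$-continuous $p$-sweepout.

At each $x$, at most $L_0$ cubes have $t_R(x)>0$, and no cell meets two of their sets $U_R$. So their effects on $\mathbf\Phi_s$ add. Each effect differs by at most $\delta$ from the corresponding effect at $x_R$. It is therefore at most $2\delta$, and it is at most $\delta-\varepsilon$ if $x\in R$.

The total change is at most $\varepsilon/2$ everywhere and at most $-\varepsilon/2$ on $X_0$. Hence $\max\mathbf\Phi_s\circ\Gamma'\le W_s-\varepsilon/4$, a contradiction. ∎

**Lemma 5.3.** *Let $\varepsilon,\delta<\kappa/4$. Suppose that $\Omega$ is $(\varepsilon,\delta)$-minimizing for $\mathbf\Phi_s$ in the open $2s$-neighborhood of $U$. Then no cell meeting $U$ is heavy, and $\Omega$ is $(\varepsilon,\delta)$-minimizing for $\mathbf\Phi$ in $U$.*

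*Proof.* A heavy cell can be emptied without raising $\mathbf\Phi_s$. Indeed, let $Q$ be heavy for $E$. Choose a slightly smaller cube $Q'\Subset\operatorname{int}Q$ with $\mu_E(\operatorname{int}Q\setminus Q')\le s^n$. Along the path $E\setminus Q'_t$, only the energy in $Q$ changes, so $\mathbf\Phi_s$ never exceeds its initial value. At the end, the energy in $Q$ is at most $Cs^n\le\kappa/2$.

Now take any path from $\Omega$, supported in a compact subset of $U$, along which $\mathbf\Phi\le\mathbf\Phi(\Omega)+\delta$. Suppose that some cell meeting $U$ becomes heavy at a first time $t_0\ge0$. Up to that time, $\mathbf\Phi_s-\mathbf\Phi$ is constant. Stop at $t_0$ and empty that cell. This gives a path with $\mathbf\Phi_s\le\mathbf\Phi_s(\Omega)+\delta$, whose final value is at most $\mathbf\Phi_s(\Omega)+\delta-\kappa/2$. This contradicts the hypothesis.

So no cell meeting $U$ is ever heavy, and $\mathbf\Phi_s-\mathbf\Phi$ is constant along the whole path. Both claims follow. ∎

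**Proposition 5.4.** *There is $L=L(M,g,p)$, independent of $\alpha$, and there are varifolds $V_s$ on $M$ such that:*

1. *$\mathbf\Phi(V_s)\to\omega_p$, and $|\delta_\Phi V_s(\xi)|\le Cs^{1/2}\|\xi\|_\infty$ for all vector fields $\xi$;*
2. *$\|V_s\|(B_s(x))\le Cs^{n-\alpha}$ for all $x$;*
3. *$V_s$ is good in some member of every $10s$-separated family of $L$ open sets.*

*Proof.* Fix $s$, and take $\Omega_i$ from Lemma 5.2 with $\varepsilon_i\to0$. The $2s$-neighborhoods of a $10s$-separated family are $2s$-separated. So the conclusion of Lemma 5.3 holds for $\Omega_i$ in some member of every $10s$-separated family of $L_0$ sets.

Balls of radius $s$ whose centers are more than $14s$ apart are $10s$-separated. It follows that $\Omega_i$ has at most $C$ heavy cells.

Restrict $\mu_{\Omega_i}$ to the other cells, and let $\mu$ be a subsequential limit. Then
$$|\mu(M)-W_s|\le C\kappa,\qquad\mu(B_{17s}(x))\le C\kappa\quad\text{for all }x .$$

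Call an open set *nice* if, in that set, $\mu$ is the energy measure of a good varifold. In any $10s$-separated family of $L_0$ sets, one member satisfies the conclusion of Lemma 5.3 for infinitely many $i$. That member is nice by Proposition 4.1. The corresponding varifolds agree on overlaps. They define a $\Phi$-stationary varifold $V'$ on the union of the nice sets.

Choose a maximal set $Y_s$ of points more than $14s$ apart whose $s$-balls are not nice. Then $\#Y_s<L_0$, and $V'$ is defined at all points farther than $14s$ from $Y_s$. Take a smooth cutoff $\chi$ that vanishes within $15s$ of $Y_s$, equals $1$ beyond distance $16s$, and satisfies $|D\chi|\le C/s$. Set $V_s=\chi V'$.

Testing the stationarity of $V'$ with $\chi\xi$ gives
$$|\delta_\Phi V_s(\xi)|\le C\kappa s^{-1}\|\xi\|_\infty\le Cs^{1/2}\|\xi\|_\infty .$$
Together with Lemma 5.1 and the bounds on $\mu$, this proves (1) and (2).

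At most $C(M,g)L_0$ members of a $10s$-separated family meet the closed $16s$-neighborhood of $Y_s$. So (3) holds for any integer $L\ge(C(M,g)+1)L_0$. ∎

## 6. Proof of Theorem 1 for $n\ge3$

For now, let $n\ge2$. Pass to a subsequence with $V_s\to V$. By Proposition 5.4, $V$ is $\Phi$-stationary and $\mathbf\Phi(V)=\omega_p$. A $0$-separated family is $10s$-separated for small $s$. Hence
$$V\text{ is good in some member of every $0$-separated family of $L$ open sets.}\tag{6.1}$$

Fix a countable base of balls. After passing to a further subsequence, each basic ball is either good for $V_s$ for all small $s$, or good for no small $s$. Let $Y$ be the set of points lying in no ball of the first kind. Sufficiently small balls around distinct points are separated, so $\#Y<L$. The varifold $V$ is good near every point outside $Y$.

Finally, $\mu_V$ has no atoms. In coordinates centered at a point $y$, test
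$$\delta_\Phi V(\xi)=\int\big(D_x\Phi\cdot\xi+\Phi\operatorname{div}\xi-\nu\cdot D\xi\,D_v\Phi\big)\,dV$$
with $\xi=\chi(x/r)x$, where $\chi$ is a cutoff equal to $1$ near $0$. As $r\to0$, dominated convergence gives $n\mu_V(\{y\})=0$.

Thus $V=m|\Sigma|$, where $\Sigma$ is the regular part of its support, and $\overline\Sigma\setminus(\Sigma\cup Y)$ is $\mathcal H^{n-2}$-null. The stability statement follows from (6.1). For $n\ge3$, the finite set $Y$ is $\mathcal H^{n-2}$-null, and Theorem 1 is proved. ∎

## 7. The case $n=2$

It remains to remove the points of $Y$. For this we will choose $\alpha$ small.

### Many sheets force stability

It is classical that nearby disjoint minimal sheets produce positive Jacobi fields. The separation between sheets is also used in [DHW, DH]. The following version assumes only an integral bound on the curvature.

**Lemma 7.1.** *Let $O\subset\mathbb R^3$ be open, and let $\Phi_j$ be uniformly elliptic and bounded in $C^\infty$. Let $\Sigma_j$ be smooth $\Phi_j$-minimal surfaces, and let $N_j\to\infty$. Suppose that, for each compact $K\subset O$ and all large $j$, the surface $\Sigma_j$ is properly embedded in a neighborhood of $K$ and*
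$$\int_{\Sigma_j\cap K}(1+|A|^2)\le C_KN_j .$$
*Fix a compact $K\subset O$ and $\eta\in(0,1)$. Then for large $j$ there is a Lipschitz function $\zeta:\Sigma_j\to[0,1]$ such that*
$$\int_{\Sigma_j\cap K}\big(1-\zeta+|\nabla\zeta|^2\big)\le\eta N_j,\qquad\mathcal Q(\zeta\varphi)\ge-\eta\int\zeta^2\varphi^2$$
*for all $\varphi\in C^1(\mathbb R^3)$ supported in $K$.*

*Proof.* Write $\Sigma=\Sigma_j$. Let $K^a$ be the closed Euclidean $a\rho$-neighborhood of $K$, where $\rho\le1$ is chosen so that $K^3\subset O$. Distances on $\Sigma$ are intrinsic. We use two standard facts.

First, let $z\in\Sigma\cap K^2$ satisfy $|A|(z)\ge1/t$, where $t\le\rho$. Then
$$\int_{B^\Sigma_t(z)}|A|^2\ge c,\tag{7.1}$$
as in [CS]. To see this, maximize $(t-\operatorname{dist}(z,\cdot))|A|$, and let $a$ be the value of $|A|$ at a maximum point. Then $|A|\le2a$ on the ball of radius $1/(2a)$ about that point. Elliptic estimates give $|\nabla A|\le Ca^2$ on the ball of half that radius, and (7.1) follows.

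Second, for a finite set $Z\subset\Sigma\cap K^2$ and $r\le\rho$,
$$\mathcal H^2\{\operatorname{dist}(\cdot,Z)<r\}\le r^2\Big(\pi\,\#Z+\int_{\Sigma\cap K^3}|A|^2\Big).\tag{7.2}$$
To see this, use geodesic polar coordinates about the nearest point of $Z$. By the Jacobi equation, the area element $\mathcal J$ satisfies $\mathcal J(r)\le r(1+\int_0^r|A|^2\mathcal J)$. Integration gives (7.2).

*Step 1: the cutoff.* We use parameters $0<\tau\ll t\ll\rho^2$. Let $Z_1$ be a maximal subset of $\{|A|\ge1/t\}\cap K^2$ with mutual distances at least $2t$. By (7.1), $\#Z_1\le CN_j$.

Call $z\in\Sigma\cap K^1$ *tame* if $\operatorname{dist}(z,Z_1)\ge3t$. Then $|A|\le1/t$ on $B_t^\Sigma(z)$. Call a tame point *exposed* if one of the two normal segments $\{z\pm\sigma\nu:0<\sigma\le\tau\}$ misses $\Sigma$. Let $Z_2$ be a maximal set of exposed points with mutual distances at least $2t$.

If $\tau/t$ is small, no Euclidean ball of radius $\tau/20$ contains three points of $Z_2$. Otherwise their intrinsic $t$-balls would be disjoint and almost flat at scale $\tau$. At that scale they would be three ordered, almost parallel graphs. Both normal segments from the point on the middle graph would then meet $\Sigma$.

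Hence $\#Z_2\le C\tau^{-3}\le N_j$ for large $j$. Put $Z=Z_1\cup Z_2$. Let $\zeta$ be the logarithmic cutoff that is $0$ where $\operatorname{dist}(\cdot,Z)\le6t$ and $1$ where $\operatorname{dist}(\cdot,Z)\ge\sqrt t$. By (7.2),
$$\int\big(1-\zeta+|\nabla\zeta|^2\big)\le C\big(t+|\log t|^{-1}\big)N_j,$$
with $C$ independent of $t$ and $\tau$. Fix $t$ so that the right side is at most $\eta N_j$. From now on, constants $C_t$ may depend on $t$, but not on $j$ or $\tau$.

*Step 2: a subsolution.* Suppose that $f=\zeta\varphi$ satisfies $\mathcal Q(f)<-\eta\int f^2$. Work on $\tilde\Sigma$. Every point within $3t$ of $\operatorname{spt}f$ is tame and not exposed. Elliptic estimates give uniformly bounded geometry there.

Choose a smooth $\chi$ with values in $[0,1]$, equal to $1$ on $\operatorname{spt}f$, supported within distance $t$ of it, and with $\|\chi\|_{C^2}\le C_t$. Put $P=b(\chi^{-2}-1)$, where $b=b(t)\ge1$ is large.

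Minimize $\mathcal Q(u)+\int Pu^2$ over $u\in W_0^{1,2}(\{\chi>0\})$ with $\int u^2=1$. Since $P=0$ on $\operatorname{spt}f$, we obtain a nonzero $u\ge0$ that is smooth in $\{\chi>0\}$ and solves
$$\mathcal Lu=(P+\eta')u,\qquad\eta'>\eta .$$
As $\operatorname{div}(\Psi\nabla u)\ge-C_tu$, the function $u$ is bounded. Normalize it so that $\sup u=1$.

Where $u>4\chi^2$, we have $\chi<1/2$. There, for large $b$,
$$\operatorname{div}\big(\Psi\nabla(u-4\chi^2)\big)\ge4\chi^2(P-C_t)-C_t>0 .$$
The weak maximum principle therefore gives $u\le4\chi^2$. In particular, $u$ extends continuously by zero and attains its maximum.

The Harnack and Schauder estimates on balls of radius $\chi/C_t$ now give
$$u+|\nabla u|+|\nabla^2u|\le C_t\,u\chi^{-2}\le4C_t .$$
Also $\mathcal Lu\ge\eta\,u\chi^{-2}$.

Let $\mathcal M(v)$ denote $-H_{\Phi_j}$ of the normal graph of $v$. For small $2$-jets, it equals $\mathcal Lv$ up to an error of at most $C_t(|v|+|\nabla v|+|\nabla^2v|)^2$. So we can fix $\tau=\tau(t,\eta)$ such that
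$$\mathcal M(\sigma u)\ge\sigma(\eta-C_t\sigma)\,u\chi^{-2}>0\quad\text{on }\{u>0\},\qquad0<\sigma\le\tau.\tag{7.3}$$

*Step 3: sliding.* Consider the pairs $(\sigma,z)$ with $0<\sigma\le\tau$, $u(z)>0$ and $z+\sigma u(z)\nu(z)\in\Sigma$. Such pairs exist, because a point where $u=1$ is not exposed. They form a compact set, because $\Sigma$ is properly embedded and so $\sigma u(z)$ has a positive lower bound on this set.

Take a pair with least $\sigma$. Near the contact point, the region just below the graph of $\sigma u$ is swept out by the graphs of $\sigma'u$ with $\sigma'<\sigma$. This region misses $\Sigma$, so $\Sigma$ touches the graph from above. Ellipticity gives $\mathcal M(\sigma u)\le0$ at $z$, contradicting (7.3). ∎

### An area growth bound

We use a multipoint form of Simon's identity [Si2]. Given $y_1,\dots,y_l\in\mathbb R^3$, put
$$X_a=\frac{x-y_a}{|x-y_a|^2},\qquad\psi=\sum_{a=1}^l\log|x-y_a|.$$
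On any smooth surface, $\operatorname{div}_\Sigma X_a=2|X_a^\perp|^2$. Apply the divergence theorem to $f^2X_a$, and bound the mean curvature term by $f^2(|X_a^\perp|^2+|A|^2)$. For $f$ compactly supported away from the $y_a$, this gives
$$\int\Big(f^2\sum_a|X_a^\perp|^2+2f\,\nabla f\cdot\nabla\psi\Big)\le l\int|A|^2f^2.\tag{7.4}$$

With $C_0$ from (2.2) and $L$ from Proposition 5.4, we now fix
$$\alpha=\min\Big\{\frac12,\frac1{2LC_0}\Big\},\qquad F(t)=\frac{e^{\alpha t}}{1+e^{\alpha t}} .$$
Then $0<F'\le\alpha F$, and so $2LC_0(F')^2\le FF'$.

Let $\Sigma_s$ be the part of $\operatorname{spt}\|V_s\|$ lying in the union of the open sets where $V_s$ is good. It is a smooth properly embedded surface in that union. It is stable in each good set, and $\mathcal H^2\llcorner\Sigma_s\le\|V_s\|$.

**Proposition 7.2.** *There is $C$ such that $\mathcal H^2(\Sigma_s\cap B_r(x))\le Cr^{2-\alpha}$ for all small $s$, all $x$ and all $r\ge s$.*

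*Proof.* Otherwise there are $s_j\to0$ with
$$\Lambda_j:=\sup_{x,\ r\ge s_j}r^{\alpha-2}\,\mathcal H^2(\Sigma_{s_j}\cap B_r(x))\to\infty .$$
Each $\Lambda_j$ is finite. Choose $(x_j,r_j)$ attaining at least half of it. Parts (1) and (2) of Proposition 5.4 give $r_j\to0$ and $r_j/s_j\to\infty$.

In a fixed chart, put $\Sigma_j=(\Sigma_{s_j}-x_j)/r_j$ and $N_j=\Lambda_jr_j^{-\alpha}\to\infty$. A subsequence of $N_j^{-1}|\Sigma_j|$ converges to a varifold $W\ne0$ in $\mathbb R^3$ with
$$\|W\|(B_R(y))\le CR^{2-\alpha}\qquad\text{for all }y\text{ and all }R>0.\tag{7.5}$$

Since $s_j/r_j\to0$, the argument with basic balls from §6 applies after rescaling. Along a subsequence, there is a set $Y'$ of fewer than $L$ points such that every other point has a neighborhood that is good for all large $j$. By (2.2), Lemma 7.1 applies in $O=\mathbb R^3\setminus Y'$.

Let $y_1\notin Y'$ be arbitrary, and let $y_2,\dots,y_l$ be the points of $Y'$, so that $l\le L$. Take $\varphi\in C_c^1(\mathbb R^3\setminus\{y_1,\dots,y_l\})$. Apply (7.4) and (2.2) to $f=\zeta\varphi$, with $\zeta$ from Lemma 7.1. Here $\beta=\eta$, and $\epsilon\to0$ because of the rescaling. Divide by $N_j$, let $j\to\infty$, and then let $\eta\to0$. We obtain
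$$\int\Big(\varphi^2\sum_a|X_a^\perp|^2+2\varphi\,\nabla\varphi\cdot\nabla\psi\Big)dW\le LC_0\int|\nabla\varphi|^2\,dW .$$
Take $\varphi=F(\psi)\chi$ with a cutoff $0\le\chi\le1$. Absorbing the term in $(F')^2$ gives
$$\int\chi^2\Big(F^2\sum_a|X_a^\perp|^2+FF'|\nabla\psi|^2\Big)dW\le C\int F^2\big(|D\chi|^2+|D\chi||D\psi|\big)dW.\tag{7.6}$$

Let $\chi$ cut off at distance $\rho$ from each $y_a$ and at a large radius $R$. Near $y_a$ we have $F(\psi)\le C|x-y_a|^\alpha$. By (7.5), the right side of (7.6) is at most $C(\rho^\alpha+R^{-\alpha})$. This tends to $0$ as $\rho\to0$ and $R\to\infty$.

Since $\|W\|$ has no atoms, $X_1^\perp=0$ holds $W$-almost everywhere. In other words, $y_1\in x+T$ for $W$-almost every $(x,T)$. Four affinely independent choices of $y_1$ force $W=0$, a contradiction. ∎

### End of the proof of Theorem 1

Let $V=m|\Sigma|$ and $Y$ be as in §6, for our choice of $\alpha$. Near each point outside $Y$, the surfaces $\Sigma_s$ are stable and coincide with the supports of $V_s$. By Theorem 2.1 they subconverge smoothly there, and their limit contains $\Sigma$. Proposition 7.2 therefore gives
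$$\mathcal H^2(\Sigma\cap B_r(x))\le Cr^{2-\alpha}\qquad\text{for all }x\text{ and all }r>0.\tag{7.7}$$

Fix $y\in Y$. There is $r_0>0$ such that $V$ is good in every annulus $B_{r_0}(y)\setminus\overline B_\rho(y)$. Otherwise we could choose $L$ annuli in which $V$ is not good, each with outer radius less than a quarter of the previous inner radius. This would contradict (6.1). So $\Sigma$ is properly embedded and stable in the punctured ball.

Use coordinates centered at $y$. Apply (7.4) with $l=1$ and $y_1=0$, together with (2.2), to $f=F(\log(|x|/r))\chi$. As in (7.6),
$$\int_\Sigma\chi^2\big(F^2|X_1^\perp|^2+FF'|\nabla\psi|^2\big)\le C\int_\Sigma F^2\big(|D\chi|^2+|D\chi||D\psi|+\chi^2\big).$$
Let $\chi$ cut off at a fixed outer radius and at an inner radius $\rho\to0$. By (7.7), the inner cutoff contributes $O(r^{-2\alpha}\rho^\alpha)$, which tends to $0$. The remaining terms on the right are bounded independently of $r$.

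On $\{r\le|x|\le2r\}$, the integrand on the left is at least $c|x|^{-2}$. Summing over dyadic annuli gives $\mathcal H^2(\Sigma\cap B_r(y))\le Cr^2$.

Now (2.2), with a cutoff at radius $\rho\to0$, shows that $\Sigma$ has finite total curvature near $y$. By (R2), the singularity is removable. The multiplicity is constant on the resulting punctured disk, so $V$ is regular at $y$. ∎

## 8. Proof of Corollary 2

We follow the strategy of Irie, Marques and Neves [IMN]. In this section, a *hypersurface* is connected and embedded, with finite area and $\mathcal H^{n-2}$-null singular set. The components of $\Sigma$ in Theorem 1 are hypersurfaces in this sense.

Let $\mathcal S(\Phi)$ be the set of finite values $\mathbf\Phi(m|\Sigma|)$. Here $\Sigma$ ranges over possibly disconnected embedded $\Phi$-minimal hypersurfaces with $\mathcal H^{n-2}$-null singular set, and $m$ over locally constant positive integer functions.

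**Claim.** *Suppose that $\mathcal S(\Phi)$ is Lebesgue null, and let $B$ be an open ball. Then there are arbitrarily small $f\in C_c^\infty(B)$ for which some $e^f\Phi$-minimal hypersurface meets $B$.*

Take a nonzero $h\ge0$ in $C_c^\infty(B)$, and let $\tau>0$. By (R3), $\omega_p(e^{\tau h}\Phi)>\omega_p(\Phi)$ for some $p$. The function $t\mapsto\omega_p(e^{th}\Phi)$ is continuous, so for some $t\in(0,\tau)$ its value lies outside $\mathcal S(\Phi)$. The realization given by Theorem 1 must then meet $B$. This proves the claim.

**(a)** For $n=2$, the set $\mathcal S(\Phi)$ is null for every $\Phi$. Indeed, by Lyapunov–Schmidt reduction, the energies of the closed $\Phi$-minimal surfaces near a given one are critical values of a smooth function of finitely many variables. Countably many such neighborhoods cover all closed $\Phi$-minimal surfaces. Now apply Sard's theorem to finite integer combinations of these functions on the product spaces.

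Let $\mathcal O_B$ be the set of $f$ for which a nondegenerate closed embedded $e^f\Phi$-minimal surface meets $B$. It is open by the implicit function theorem.

It is also dense. The claim gives a minimal surface $\Sigma$ meeting $B$ after an arbitrarily small perturbation. Multiply the new integrand by $e^{\tau\rho}$, where $\rho$ is smooth and equals $\operatorname{dist}(\cdot,\Sigma)^2$ near $\Sigma$. Then $\Sigma$ stays minimal, and its second variation increases by $\tau$ times a positively weighted $L^2$ form. So $\Sigma$ is nondegenerate for small $\tau>0$.

Intersecting the sets $\mathcal O_B$ over a countable base of balls proves (a).

**(b)** Suppose that, for all $f$ in some nonempty open set $\mathcal O$, there are only finitely many $e^f\Phi$-minimal hypersurfaces. Then $\mathcal S(e^f\Phi)$ is countable for every $f\in\mathcal O$.

Start at a point of $\mathcal O$ and apply the claim repeatedly. At each step, use a ball disjoint from the closures of the hypersurfaces already constructed. Each step preserves these hypersurfaces and adds a new one. Choose the perturbations so small that they converge in $C^\infty$ within $\mathcal O$. The limit integrand has infinitely many minimal hypersurfaces, a contradiction. ∎
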